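\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\g}{\mathfrak g}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\C}{\mathbb C}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\la}{\lambda}

\title{Quantum groups and affine vertex algebras at all admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}

\noindent ABSTRACT. The ordinary modules of a simple affine vertex algebra $L_k(\g)$ at admissible level form a braided fusion category. These categories control the coset constructions and level-rank dualities that produce rational building blocks for $\cW$-algebras. Creutzig, Huang, and Yang conjectured that each of them is the semisimplified category of tilting modules for a quantum group at a root of unity. We prove this conjecture for every simple Lie algebra and every admissible level. The only comparison with quantum groups that we assume is Drinfeld's theorem for a formal parameter. In particular, at positive integer level we recover Finkelberg's theorem, with no levels excluded and without passing through negative level. As an application, we extend symplectic level-rank duality to the admissible levels with odd denominator. The free fermions are replaced by a simple vertex superalgebra whose bifundamental fields have weight $q/2$, where $q$ is the denominator.

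\section{Introduction}

Simple affine vertex algebras $L_k(\g)$ at admissible level are a main source of strongly rational vertex algebras. Drinfeld-Sokolov reduction turns them into the exceptional $\cW$-algebras, which are rational by \cite{Ar1,McR}. Their diagonal cosets give the minimal series of principal $\cW$-algebras in the simply-laced types \cite{ACL}. In type $C$ they give the rational quotients $\cC_\ell(n)$ of the universal algebra $\cW^{\fsp_2}_\infty$ of Creutzig, Kovalchuk, and Linshaw \cite{CKL}. In \cite{CFLN,CKL} it is proposed that the exceptional $\cW$-algebras of classical type are assembled from rational blocks of this kind.

Assembling vertex algebras is a categorical operation. A simple extension of $U\otimes V$ in which $U$ and $V$ are mutual commutants amounts to a braid-reversed equivalence between a category of $U$-modules and a category of $V$-modules \cite{CKM}. In the cosets above, one side is the category $\KL_k(\g)$ of ordinary $L_k(\g)$-modules. Its expected description is in terms of quantum groups, but so far this description has mostly been available for fusion rules only. For instance, the branching rules for $\cC_\ell(n)$ in \cite{CKL} rest on a comparison of fusion rules, and the free fermion level-rank duality used there requires integer level.

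We recall what is known. Drinfeld identified the braided category defined by the Knizhnik-Zamolodchikov (KZ) equations with the category of modules for the quantum group, over formal power series in the inverse of the level \cite{Dr}. Kazhdan and Lusztig obtained an equivalence at negative level \cite{KL}. From it, Finkelberg deduced the equivalence at positive integer level, apart from a few small levels in type $E$ \cite{Fi}. Huang asked for a proof that avoids negative level \cite{Hu}; see \cite{CGP} for an approach in the classical types and $G_2$.

At a general admissible level, Creutzig, Huang, and Yang constructed the braided tensor structure on $\KL_k(\g)$ and conjectured the corresponding equivalence \cite{CHY}. Rigidity and the fusion rules were established in the simply-laced types in \cite{Cr}, and rigidity in general follows from a theorem of Etingof and Penneys \cite{EP}. The conjecture is known for $\mathfrak{sl}_2$ \cite{MY2}, and type $A$ has been treated very recently in \cite{LW}; see also \cite{CGY}. To our knowledge it has remained open in the other types. The recognition theorems of \cite{KWe,TW} rely on Hecke and BMW algebras, and do not reach the exceptional types.

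\subsection{Main result}
Let $\g$ have lacity $r$, and let $\kappa=k+h^\vee$. Denote by $\cC(\g,\kappa)$ the quotient of the category of tilting modules for the quantum group at $v=e^{\pi i/r\kappa}$ by its negligible morphisms.

\begin{theorem}\label{main}
For every simple Lie algebra $\g$ and every admissible level $k$, there is an equivalence of ribbon fusion categories
$$\KL_k(\g)\simeq\cC(\g,\kappa)$$
which preserves the highest weights of simple objects.
\end{theorem}

The right side can be conjugated by field automorphisms, and this changes the denominator of $\kappa$. So Theorem \ref{main} transports constructions from integer level to fractional level. We illustrate this with the level-rank duality that enters \cite{CKL}.

\begin{theorem}\label{levelrank}
Let $n,m\geq1$, let $q>0$ be odd and coprime to $p=n+m+1$, and set $k=\frac pq-n-1$ and $k'=\frac pq-m-1$. Then
$$A_q(n,m)=\bigoplus_{\la}L_k(\la)\otimes L_{k'}(\la^t)$$
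has the structure of a simple vertex operator superalgebra extending $L_k(\fsp_{2n})\otimes L_{k'}(\fsp_{2m})$. Here $\la$ runs over the partitions with at most $n$ rows and at most $m$ columns, and $\la^t$ is the transpose. The summand labelled by $\la$ has parity $|\la|$ and lowest conformal weight $q|\la|/2$. The two affine subalgebras are mutual commutants.
\end{theorem}

The idea of the proof of Theorem \ref{main} is as follows. Both categories are limits of one generic category as the level tends to $k$. A limit depends on a choice of lattices in the spaces of morphisms, and Drinfeld's theorem gives no information about these lattices. We do not try to match them. Two lattices in a vector space induce filtrations on their reductions which have the same associated graded space. We arrange that the associated graded object is again a braided fusion category. Both categories are then deformations of it, and Ocneanu rigidity shows that they are equivalent. The resulting equivalence is not explicit.

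This argument needs spaces of morphisms whose dimension does not drop in the limit. Tensor products with minuscule modules have this property, but $E_8$, $F_4$, and $G_2$ have no minuscule modules. We therefore also use the module whose highest weight is the highest short root. For this module one multiplicity can drop by one next to a wall of the alcove, and we have to find a splitting that works for both limits at once.

Several ingredients have precedents. The description of a braided category by braiding matrices on paths goes back to Ocneanu and Wenzl, and is used in \cite{KWe,TW}. The comparison of two lattices is modelled on Langton's argument for vector bundles \cite{La}. The consequence of Ocneanu rigidity that gauge orbits of fusion categories are closed appears in \cite{HT}. Singular vectors as obstructions to intertwining operators among Weyl modules were studied in \cite{MY1}.

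\subsection{Organization}
In Section \ref{sec:prelim} we state the results that we use about affine vertex algebras, quantum groups, and the KZ equations. In Section \ref{sec:spec} we define a specialization of the generic category, and show that $\cC(\g,\kappa)$ is one. In Section \ref{sec:affine} we show that $\KL_k(\g)$ is another. In Section \ref{sec:recon} we compare the two and prove Theorem \ref{main}. In Section \ref{sec:app} we give applications, including Theorem \ref{levelrank}.

\section{Vertex algebras and quantum groups}\label{sec:prelim}

\subsection{Admissible weights}
Normalize the invariant form so that long roots have square length $2$. Let $\theta$ be the highest root and $\theta_s$ the highest short root. If $r=1$, all roots count as short. Let $P_+$ be the set of dominant weights, and $V_\la$ the simple $\g$-module of highest weight $\la\in P_+$. Write $\kappa=p/q$ with $p,q$ coprime and positive, and set
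$$\gamma=\begin{cases}\theta,&\gcd(q,r)=1,\\ \theta_s,&\text{otherwise},\end{cases}\qquad l=p-1-\langle\rho,\gamma^\vee\rangle.$$
The level $k=\kappa-h^\vee$ is admissible exactly when $l\geq0$. Define
$$\cA=\{\la\in P_+\,|\,\langle\la,\gamma^\vee\rangle\leq l\},\qquad \overline{\cA}=\{\la\in P_+\,|\,\langle\la,\gamma^\vee\rangle\leq l+1\}.$$
We call $\la\in\cA$ \emph{extreme} if $\langle\la,\gamma^\vee\rangle=l$. If $\cA=\{0\}$, both sides of Theorem \ref{main} are the category of vector spaces, so we assume that $\cA\neq\{0\}$.

Let $\widehat W$ be generated by the Weyl group and the reflection $s_0$ in the hyperplane $\langle\la+\rho,\gamma^\vee\rangle=p$, acting by the dot action. Distinct weights in $\overline\cA$ lie in distinct $\widehat W$-orbits. If $\la$ is extreme, then $s_0\cdot\la=\la+\gamma$.

\subsection{Affine vertex algebras}
Let $\Delta(\la)$ be the Weyl module of level $k$ with top space $V_\la$, and let $\nabla(\la)$ be the contragredient of the Weyl module with top space $V_\la^*$. The image of the canonical map $\Delta(\la)\to\nabla(\la)$ is the simple module $L(\la)=L_k(\la)$. On the subspace of degree $n$, $L_0$ acts by $h_\la+n$, where $h_\la=(\la,\la+2\rho)/2\kappa$. We use the following facts.
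\begin{enumerate}
\item[(A1)] If $L(\mu')$ is a composition factor of $\Delta(\mu)$, then $\mu'\in\widehat W\cdot\mu$ \cite{KK}. For $\mu\in\cA$, the maximal submodule of $\Delta(\mu)$ is generated by a singular vector of weight $s_0\cdot\mu$ \cite{KW}.
\item[(A2)] $\KL_k(\g)$ is semisimple, with simple objects $L(\la)$ for $\la\in\cA$ \cite{Ar2}.
\item[(A3)] $\KL_k(\g)$ has the braided tensor structure of \cite{HLZ}, by \cite{CHY}. Morphisms out of tensor products are intertwining operators. The associativity and braiding isomorphisms are given by analytic continuation of compositions of intertwining operators.
\end{enumerate}
We orient the braiding so that it contributes the factor $e^{\pi i(h_\mu-h_{\la_1}-h_{\la_2})}$ in the channel $\mu$ of $L(\la_1)\boxtimes L(\la_2)$.

\subsection{Fusion categories}
Let $\cC$ be a semisimple braided monoidal category with simple unit and finitely many simple objects. Suppose there is a permutation $Y\mapsto Y^*$ of the simple objects such that $\dim\Hom(Z\otimes Y,\mathbf 1)=\delta_{Z,Y^*}$ for all simple $Y,Z$. Then $\cC$ is rigid \cite{EP}. This applies to $\KL_k(\g)$, where $Y^*$ is the contragredient module. So $\KL_k(\g)$ is a ribbon fusion category with twist $e^{2\pi iL_0}$.

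We also use \emph{Ocneanu rigidity}: every formal deformation of the associator and braiding of a braided fusion category over $\C$ is trivial \cite[Section 2]{ENO}.

\subsection{Quantum groups}
We take Lusztig's divided power form \cite{Lu}, with parameter $e^{\pi i(\alpha,\alpha)/2\kappa}$ attached to a root $\alpha$. The $R$-matrix acts on a product of highest weight vectors by $e^{\pi i(\la,\mu)/\kappa}$. We use the following facts; see \cite{AP,Sa}.
\begin{enumerate}
\item[(Q1)] For $\la\in\cA$ the Weyl module $T_\la$ is simple and tilting. These are the simple objects of the ribbon fusion category $\cC(\g,\kappa)$, and the twist of $T_\la$ is $e^{2\pi ih_\la}$.
\item[(Q2)] The multiplicity of $T_\mu$ in $T_{\la_1}\otimes T_{\la_2}$ in $\cC(\g,\kappa)$ is $\sum_w(-1)^w[V_{\la_1}\otimes V_{\la_2}:V_{w\cdot\mu}]$, summed over those $w\in\widehat W$ with $w\cdot\mu\in P_+$.
\item[(Q3)] Tensor products of the $T_\la$ have Weyl and dual Weyl filtrations. If $v$ is deformed over a discrete valuation ring, the spaces of morphisms between these products are free and commute with base change.
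\end{enumerate}

\subsection{The generic category}\label{sec:generic}
Consider a semisimple braided category whose simple objects are labelled by dominant weights, and write $H(\la_1,\la_2;\mu)=\Hom(\la_1\otimes\la_2,\mu)$. A bracketed product of three simple objects is called a \emph{word}, and the two factors inside the bracket are its \emph{inner pair}. Morphisms out of a word decompose into \emph{channels} $\mu$:
\begin{equation}\label{channels}\begin{split}
\Hom((\la_1\otimes\la_2)\otimes\la_3,\nu)&=\bigoplus_\mu H(\la_1,\la_2;\mu)\otimes H(\mu,\la_3;\nu),\\
\Hom(\la_1\otimes(\la_2\otimes\la_3),\nu)&=\bigoplus_\mu H(\la_2,\la_3;\mu)\otimes H(\la_1,\mu;\nu).
\end{split}\end{equation}
The morphism out of the inner pair is always written first. By a \emph{recoupling} we mean one of the following: the isomorphism $F$ from the first space to the second, its inverse, or the isomorphism
$$B:\Hom((\la_1\otimes\la_2)\otimes\la_3,\nu)\to\Hom((\la_1\otimes\la_3)\otimes\la_2,\nu)$$
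induced by the braiding. We write $\Phi_{\mu'\mu}$ for the block of a recoupling $\Phi$ from channel $\mu$ to channel $\mu'$.

Now replace $1/\kappa$ by a complex variable $x$, and put $h_\mu(x)=x(\mu,\mu+2\rho)/2$. In the \emph{KZ category}, $H(\la_1,\la_2;\mu)=\Hom_\g(V_{\la_1}\otimes V_{\la_2},V_\mu)$. Its recouplings are defined by the KZ equations
$$\frac{\partial\Psi}{\partial z_i}=x\sum_{j\neq i}\frac{\Psi\circ\Omega_{ij}}{z_i-z_j},\qquad \Psi(z_1,z_2,z_3)\in\Hom_\g(V_{\la_1}\otimes V_{\la_2}\otimes V_{\la_3},V_\nu).$$
By translation invariance and homogeneity, these reduce to a Fuchsian equation in one variable $z$. Given a word, we choose $z$ so that the inner pair collides at $z=0$. After a common shift, the residue at $z=0$ acts on the channel $\mu$ by $h_\mu(x)$. For irrational $x$, each $c$ in the channel $\mu$ is the leading coefficient of a unique solution
\begin{equation}\label{frobenius}
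\Psi_\mu(c)=z^{h_\mu(x)}(c+c_1z+c_2z^2+\cdots),
\end{equation}
and this solution is meromorphic in $x\in\C$. In this way each side of \eqref{channels} is identified with a space of solutions, and the recouplings are given by analytic continuation.

Let $R$ be the ring of germs of holomorphic functions of $x$ at $1/\kappa$. It is a discrete valuation ring with uniformizer $t=x-1/\kappa$. Let $K$ be its fraction field. Both the KZ category and the category of finite-dimensional type $1$ modules for the quantum group at $v=e^{\pi ix/r}$ are defined over $K$.

\begin{proposition}\label{drinfeld}
Fix finitely many recouplings. Over a finite extension of $K$, there are isomorphisms between the spaces $H(\la_1,\la_2;\mu)$ of the KZ category and those of the quantum group which intertwine these recouplings.
\end{proposition}

\begin{proof}
In suitable bases, the recouplings on both sides have entries in the field $\mathcal M$ of meromorphic functions on $\C$. The required isomorphisms are the solutions of a finite system of polynomial equations over $\mathcal M$. Drinfeld's theorem \cite{Dr} says that the two braided categories are equivalent over $\C[[x]]$, with highest weights preserved. (By the uniqueness part of his theorem, it does not matter whether the KZ equations are written on tensor products or on their duals.) So the system has a solution over $\C((x))\supset\mathcal M$. By the Nullstellensatz it has one over a finite extension of $\mathcal M$. Since $\mathcal M\subset K$, the claim follows.
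\end{proof}

\section{Specializations}\label{sec:spec}

\subsection{Short pairs}
Let $S\subseteq\cA$ be the set of weights in $\cA$ that are minuscule or equal to $\theta_s$. We will use the standard formula
$$[V_\la\otimes V_a:V_\mu]=\dim\{y\in V_a[\mu-\la]\ |\ e_i^{\langle\la,\alpha_i^\vee\rangle+1}y=0\text{ for all }i\}.$$
For $a\in S$ it shows that the multiplicity is $1$ when $\la,\mu\in P_+$ and $\mu-\la$ is a nonzero weight of $V_a$. It also gives
\begin{equation}\label{zeroweight}
[V_\la\otimes V_{\theta_s}:V_\la]=|I_\la|,\qquad I_\la=\{i\ |\ \alpha_i\text{ is short and }\langle\la,\alpha_i^\vee\rangle>0\}.
\end{equation}

A pair $(\la_1,\la_2)$ of weights in $\cA$ is called \emph{short} if $\la_2\in S$ or $\la_1+\la_2\in\cA$. A recoupling is called \emph{short} if $\la_1,\la_2,\la_3,\nu\in\cA$ and the inner pairs of both words are short. A triple $(\la_1,\la_2;\mu)$ is called \emph{critical} if $\la_2=\gamma\in S$ and $\la_1=\mu$ is extreme. Critical triples occur only when $\gamma=\theta_s$.

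\begin{lemma}\label{constituents}
Let $(\la_1,\la_2)$ be short. The highest weights of $V_{\la_1}\otimes V_{\la_2}$ lie in $\overline\cA$, unless $\la_2=\gamma\in S$ and $\la_1$ is extreme. In that case there is one further highest weight $\la_1+\gamma=s_0\cdot\la_1$, of multiplicity one.
\end{lemma}

\begin{proof}
The highest weights have the form $\la_1+\beta$, with $\beta$ a weight of $V_{\la_2}$. If $\la_1+\la_2\in\cA$, they all lie in $\cA$. If $\la_2\in S$, then $\langle\beta,\gamma^\vee\rangle\leq1$ unless $\beta=\la_2=\gamma$, where the value is $2$.
\end{proof}

\begin{lemma}\label{connected}
Every $\la\in\cA$ is reached from $0$ by a sequence of steps inside $\cA$, each of which adds a nonzero weight of some $V_a$ with $a\in S$.
\end{lemma}

\begin{proof}
We use induction on $|\la|$. The claim is clear if $\la$ is zero or minuscule. Otherwise $\langle\la,\theta_s^\vee\rangle\geq2$, so $|\la-\theta_s|<|\la|$. Also $\theta_s\in S$: if $\gamma=\theta_s$ then $l\geq2$, and otherwise $\langle\theta_s,\gamma^\vee\rangle=1\leq l$.

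Let $\Sigma$ be the real simplex of dominant $\xi$ with $\langle\xi,\gamma^\vee\rangle\leq l$. Since $0\in\Sigma$, reflecting a point from the outer side of a wall of $\Sigma$ to the inner side does not increase its norm. The reflections in the walls through $\la$ generate a finite group. Using them, we move $\la-\theta_s$ to a point $\mu=\la-\beta$ that satisfies the inequalities of all these walls. Here $\beta$ is a short root and $|\mu|<|\la|$.

Suppose that $\mu$ violates the inequality of another wall, whose inner normal is the root $\alpha$. The integral affine function defining this wall is at least $1$ at $\la$, and it drops by $\langle\beta,\alpha^\vee\rangle\leq2$. So it equals $1$ at $\la$, and $\beta=\alpha$. Then $\mu$ is the mirror image of $\la$ in this wall, so $|\mu|\geq|\la|$. This is a contradiction, and hence $\mu\in\cA$.
\end{proof}

\subsection{Definition and first example}
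From now on $H(\la_1,\la_2;\mu)$ denotes the $K$-vector space belonging to one of the two generic categories. By a lattice we mean an $R$-lattice of full rank.

\begin{definition}\label{def:spec}
Let $\cC$ be a ribbon fusion category whose simple objects are labelled by $\cA$, with unit $0$. A \emph{specialization} to $\cC$ consists of lattices $\Lambda\subseteq M$ in $H(\la_1,\la_2;\mu)$ for all $\la_1,\la_2,\mu\in\cA$, together with an identification of the image $N$ of $\Lambda$ in $M/tM$ with $\Hom_\cC(\la_1\otimes\la_2,\mu)$. We require the following for all short recouplings $\Phi$ and all $\mu,\mu'\in\cA$.
\begin{enumerate}
\item[(S0)] $\Lambda=M$ if $(\la_1,\la_2)$ is short and the triple is not critical.
\item[(S1)] $\Phi_{\mu'\mu}(\Lambda\otimes M)\subseteq M\otimes M$.
\item[(S2)] $\Phi_{\mu'\mu}(\Lambda\otimes\Lambda)\subseteq M\otimes\Lambda$. Modulo $t$, this map induces the corresponding block $N\otimes N\to N\otimes N$ of the recoupling in $\cC$.
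\end{enumerate}
\end{definition}

Here $\Lambda$, $M$, and $N$ carry the labels of the tensor factor in which they appear. A specialization remains one when $R$ is replaced by its integral closure in a finite extension of $K$, and $t$ by a uniformizer.

\begin{proposition}\label{quantum}
The generic category of the quantum group has a specialization to $\cC(\g,\kappa)$. For a critical triple $(\la,\gamma;\la)$, we have $\dim N=|I_\la|-1$.
\end{proposition}

\begin{proof}
Using the Weyl modules over $R$, set
$$\Lambda=\Hom(T_{\la_1}\otimes T_{\la_2},T_\mu),\qquad M^\vee=\Hom(T_\mu,T_{\la_1}\otimes T_{\la_2}).$$
Let $M$ be the lattice dual to $M^\vee$ under composition. A morphism to $T_\mu$ at $t=0$ is negligible exactly when its composition with every morphism from $T_\mu$ vanishes. By (Q3), $N$ is therefore the space of morphisms in $\cC(\g,\kappa)$. The dimension formula and (S0) follow from (Q2), Lemma \ref{constituents}, and \eqref{zeroweight}.

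To pair $\Phi_{\mu'\mu}(f\otimes f')$ with $g\otimes g'\in M^\vee\otimes M^\vee$, we apply $g'$, then $g$, then an associativity or braiding isomorphism, then $f$, and finally $f'$. If $f\in\Lambda$, the composite of everything before $f'$ lies in $M^\vee$, which gives (S1). If $f,f'\in\Lambda$, the composite of everything after $g'$ lies in $\Lambda$. Reduction modulo $t$ and the quotient by negligible morphisms are braided monoidal functors, so (S2) holds.
\end{proof}

\section{The category $\KL_k(\g)$ as a specialization}\label{sec:affine}

\subsection{Intertwining operators}
Let $\Delta_R(\mu)$ and $\nabla_R(\mu)$ be the modules over $R$ at level $1/x-h^\vee$. The canonical map between them is an isomorphism for irrational $x$. So $\Delta_R(\mu)\subseteq\nabla_R(\mu)$, and the quotient $Q(\mu)$ is a torsion $R$-module with $Q(\mu)/tQ(\mu)=\nabla(\mu)/L(\mu)$.

Set $M=R\otimes\Hom_\g(V_{\la_1}\otimes V_{\la_2},V_\mu)$. Each $f\in M$ is the top component of a unique intertwining operator $\cY_f$ from $\Delta_R(\la_1)\otimes\Delta_R(\la_2)$ to $\nabla_R(\mu)$. This is the usual identification of three-point coinvariants of Weyl modules with $\g$-coinvariants, which holds at every noncritical level; see \cite{Li,TK}. For $u_i\in V_{\la_i}$, write
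$$\cY_f(u_1,z)u_2=\sum_{n\geq0}\varphi_n(u_1\otimes u_2)\,z^{h_\mu(x)-h_{\la_1}(x)-h_{\la_2}(x)+n},\qquad\varphi_0=f.$$
Each $\varphi_n$ is a $\g$-module map to the degree $n$ part of $\nabla_R(\mu)$. The commutator formula gives
\begin{equation}\label{ward}
J_m\,\varphi_n(u_1\otimes u_2)=\varphi_{n-m}(Ju_1\otimes u_2),\qquad J\in\g,\quad m>0.
\end{equation}
We say that $f$ \emph{lifts} if every $\varphi_n$ takes values in $\Delta_R(\mu)$.

For $\la_1,\la_2,\mu\in\cA$, let $N\subseteq M/tM$ be the space of top components of intertwining operators from $L(\la_1)\otimes L(\la_2)$ to $L(\mu)$. An intertwining operator is determined by its top component, so $N=\Hom(L(\la_1)\boxtimes L(\la_2),L(\mu))$. Let $\Lambda\subseteq M$ be the preimage of $N$.

\begin{lemma}\label{descend}
Let $\la_1,\la_2,\mu\in\cA$. If $f\in M$ lifts, then $f\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\cY$ be the reduction of $\cY_f$ modulo $t$. On top spaces it takes values in $L(\mu)$. By the commutator and iterate formulas, all its values lie in $L(\mu)$.

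Let $I$ be the maximal ideal of the universal affine vertex algebra, and let $u\in I$. Since $I$ kills $L(\mu)$, every matrix coefficient of $Y(u,y)\cY(w_1,z)w_2$ vanishes. Such a matrix coefficient is the expansion of a rational function of $y$. Its expansions at $y=z$ and $y=0$ are the matrix coefficients of $\cY(Y(u,y-z)w_1,z)w_2$ and $\cY(w_1,z)Y(u,y)w_2$, so these vanish as well. Hence $\cY$ factors through $\Delta(\la_i)/I\cdot\Delta(\la_i)$ for $i=1,2$. This quotient is $L(\la_i)$ by (A2).
\end{proof}

\begin{lemma}\label{lift}
Let $(\la_1,\la_2)$ be short, and let $V_\mu$ occur in $V_{\la_1}\otimes V_{\la_2}$.
\begin{enumerate}
\item If $(\la_1,\la_2;\mu)$ is not critical, every $f\in M$ lifts.
\item Suppose it is critical, and set $n_0=h_{\mu+\gamma}-h_\mu$. Then every $f\in\Lambda$ lifts. For every $f\in M$ and $n<n_0$, the map $\varphi_n$ takes values in $\Delta_R(\mu)$.
\end{enumerate}
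\end{lemma}

\begin{proof}
Suppose that $f$ does not lift, and let $n$ be minimal such that $\varphi_n$ has nonzero image $E$ in $Q=Q(\mu)$. By \eqref{ward}, $E$ is killed by all positive modes. Choose $j$ maximal with $E\subseteq t^jQ$. Then $E$ has nonzero image in $t^jQ/t^{j+1}Q$, which is a quotient of $\nabla(\mu)/L(\mu)$. So there is a highest weight $\mu'$ of $V_{\la_1}\otimes V_{\la_2}$ such that $L(\mu')$ is a composition factor of $\nabla(\mu)/L(\mu)$, and $h_{\mu'}=h_\mu+n>h_\mu$. By (A1) and Lemma \ref{constituents}, the triple is critical, $\mu'=\mu+\gamma$, and $n=n_0$. This proves (1) and the last assertion of (2).

Now let the triple be critical. By (A1), $Q$ vanishes in degrees below $n_0$, so its degree $n_0$ part $Q[n_0]$ is killed by the positive modes. By the Sugawara formula, $L_0$ acts on the $V_{\mu'}$-isotypic part of $Q[n_0]$ by $h_{\mu'}(x)$. It also acts by $h_\mu(x)+n_0$. The difference is an affine function of $x$ with nonzero constant term, so it has at most a simple zero. Therefore $tQ[n_0]=0$.

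If $f\in\Lambda$, then $\varphi_{n_0}$ takes values in $\Delta_R(\mu)+t\nabla_R(\mu)$. Its image in $Q$ is then contained in $tQ[n_0]=0$. By the first paragraph, $f$ lifts.
\end{proof}

\subsection{Four-point functions}
Call a $K$-linear combination of the solutions \eqref{frobenius} \emph{regular} if it is holomorphic at $t=0$. The KZ equations depend holomorphically on $x$. So the regular solutions form a lattice, its reduction modulo $t$ is the full space of solutions at level $k$, and recouplings preserve regularity. The solution $\Psi_\mu(c)$ is regular exactly when all its coefficients in \eqref{frobenius} are regular.

For irrational $x$, the top-space matrix coefficient of the composition of $\cY_f$ and $\cY_{f'}$ is $\Psi_\mu(f\otimes f')$ \cite{TK}. Its $n$-th coefficient is obtained by inserting the values of $\varphi_n$ into $\cY_{f'}$. This has two consequences.
\begin{enumerate}
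\item[(a)] If $f$ lifts and $f'\in M$, then $\Psi_\mu(f\otimes f')$ is regular.
\item[(b)] If in addition all labels are in $\cA$ and $f'\in\Lambda$, its reduction is the top-space matrix coefficient of the composition of the corresponding intertwining operators among simple modules.
\end{enumerate}
For (b), note that the reduction of $\cY_{f'}$ factors through $\Delta(\mu)\to L(\mu)$.

\begin{lemma}\label{regular}
Consider a word with short inner pair. If $\sum_\mu\Psi_\mu(c_\mu)$ is regular, then $c_\mu\in M\otimes M$ for all $\mu\in\cA$.
\end{lemma}

\begin{proof}
Choose a basis of $M\otimes M$ in each channel. Suppose first that no channel has a critical inner triple. By Lemma \ref{lift} and (a), the corresponding solutions $\Psi_\mu(c)$ are regular. Their reductions have leading terms $z^{h_\mu}\bar c$, where the exponents are real and the vectors $\bar c$ are linearly independent. So the reductions are linearly independent. Hence these solutions are a basis of the lattice of regular solutions, and the claim follows.

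Now suppose that the channel $\mu$ has a critical inner triple, and set $\mu_+=\mu+\gamma$. The solutions in all other channels are still regular. For $c\in M\otimes M$ in the channel $\mu$ we have $tc\in\Lambda\otimes M$, so $\Psi_\mu(tc)$ is regular. By Lemma \ref{lift}(2), its first $n_0$ coefficients are divisible by $t$. Its reduction is thus either zero or a solution with leading exponent at least $h_\mu+n_0=h_{\mu_+}$.

Among the highest weights in the tensor product of the inner pair, $\mu_+$ has strictly the largest exponent. So this reduction equals that of $\Psi_{\mu_+}(c')$ for some $c'\in M\otimes M$. Then
$$\Psi_\mu(c)-t^{-1}\Psi_{\mu_+}(c')$$
is regular, and its reduction has leading term $z^{h_\mu}\bar c$. Using these solutions in place of the $\Psi_\mu(c)$, we again obtain a basis of the lattice of regular solutions. The modification affects only the channel $\mu_+$, which is not in $\cA$.
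\end{proof}

\begin{proposition}\label{affine}
The lattices $\Lambda\subseteq M$ define a specialization of the KZ category to $\KL_k(\g)$.
\end{proposition}

\begin{proof}
Condition (S0) follows from Lemmas \ref{descend} and \ref{lift}(1). Let $\Phi$ be a short recoupling, and take $f\otimes f'\in\Lambda\otimes M$ in a channel $\mu\in\cA$. Then $f$ lifts, so $\Psi=\Psi_\mu(f\otimes f')$ is regular by (a). Its analytic continuation $\Phi(\Psi)$ is also regular, and Lemma \ref{regular} gives (S1).

Suppose also that $f'\in\Lambda$. For $\mu'\in\cA$, apply the $(\mu',\mu)$ block of the recoupling in $\KL_k(\g)$ to $\bar f\otimes\bar f'$, and lift the result to $c_{\mu'}\in\Lambda\otimes\Lambda$. By (b) and (A3), the regular solution
$$\Phi(\Psi)-\sum_{\mu'\in\cA}\Psi_{\mu'}(c_{\mu'})$$
vanishes at $t=0$. Dividing by $t$ and applying Lemma \ref{regular}, we obtain
$$\Phi_{\mu'\mu}(f\otimes f')\in c_{\mu'}+t(M\otimes M).$$
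Since $tM\subseteq\Lambda$, this proves (S2).
\end{proof}

\section{Reconstruction}\label{sec:recon}

\subsection{Set-up}
There are finitely many short recouplings. We apply Proposition \ref{drinfeld} to them and identify the spaces $H$ of the two generic categories. This requires a finite extension of $K$; we keep the notation $K$, $R$, $t$ for the extension, its valuation ring, and a uniformizer. We now have two specializations in the same spaces $H$, with the same short recouplings:
$$(\Lambda,M,N)\ \text{ to }\ \cC=\cC(\g,\kappa),\qquad(\Lambda',M',N')\ \text{ to }\ \cC'=\KL_k(\g).$$
The comparison has three steps.
\begin{enumerate}
\item We show that $\dim N=\dim N'$ for all triples $(\la,a;\mu)$ with $a\in S$.
\item For each such triple we find one projection of $H$ that is adapted to both specializations.
\item We deform $\cC$ and $\cC'$ to a common braided fusion category.
\end{enumerate}

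\subsection{Step 1: multiplicities}

\begin{lemma}\label{mult}
For $\la,\mu\in\cA$ and $a\in S$, the spaces $N$ and $N'$ of the triple $(\la,a;\mu)$ have the same dimension.
\end{lemma}

\begin{proof}
By (S0) we need only consider a critical triple $(\la,\gamma;\la)$. The object $\gamma=\theta_s$ is self-dual. For $\xi\in\cA$, consider the short recoupling
$$F:\Hom((\xi\otimes\gamma)\otimes\gamma,\xi)\to\Hom(\xi\otimes(\gamma\otimes\gamma),\xi).$$
The channel $0$ of the target is one-dimensional, so $\tau_{\xi,\mu}=F_{0\mu}(F^{-1})_{\mu0}$ is a scalar. In a ribbon fusion category with quantum dimensions $d$, this scalar is the normalized trace of the projection of $\xi\otimes\gamma$ onto its $\mu$-isotypic part. Thus
\begin{equation}\label{tau}
\tau_{\xi,\mu}=\frac{d_\mu\,\dim\Hom(\xi\otimes\gamma,\mu)}{d_\xi\,d_\gamma},\qquad\sum_{\mu\in\cA}\tau_{\xi,\mu}=1.
\end{equation}

If $\mu\in\cA$ and $\mu\neq\xi$, no critical triple enters $\tau_{\xi,\mu}$. By (S0) and (S2), the generic value of $\tau_{\xi,\mu}$ then lies in $R$, and it reduces to the value in $\cC$ and also to the value in $\cC'$. So these two values agree.

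Taking $\xi=\gamma$ and $\mu=0$ shows that $d_\gamma^2$ is the same in both categories. Taking $\xi=\la$ and using the sum in \eqref{tau} shows that $\tau_{\la,\la}$ is the same in both. Hence $\dim N'=\pm\dim N$, and the claim follows.
\end{proof}

\subsection{Step 2: a common splitting}

\begin{lemma}\label{split}
For $\la,\mu\in\cA$ and $a\in S$, there is an idempotent endomorphism $\pi$ of $H(\la,a;\mu)$ with the following properties. We have $\pi(M)\subseteq\Lambda$, and the reduction of $\pi$ is a projection of $M/tM$ onto $N$. The same holds for $(\Lambda',M',N')$.
\end{lemma}

\begin{proof}
If the triple is not critical, take $\pi=1$. So consider a critical triple $(\la,\gamma;\la)$, and put $H=H(\la,\gamma;\la)$ and $m=|I_\la|$. By Proposition \ref{quantum} and Lemma \ref{mult}, $\dim H=m$ and $\dim N=\dim N'=m-1$. If $m=1$, take $\pi=0$. Assume that $m\geq2$.

\smallskip\noindent\emph{Vectors and covectors.}
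For $i\in I_\la$, the fundamental weight $\omega_i$ lies in $\cA$. It is not extreme, since $\la\neq\omega_i$. The spaces $H(\la-\omega_i,\omega_i;\la)$ and $H(\omega_i,\gamma;\omega_i)$ are one-dimensional, and (S0) applies to both. Let $c_i$ and $x_i$ generate their lattices $\Lambda=M$. The recoupling
$$F:\Hom(((\la-\omega_i)\otimes\omega_i)\otimes\gamma,\la)\to\Hom((\la-\omega_i)\otimes(\omega_i\otimes\gamma),\la)$$
is short. Define $f_i\in H$ and $g_i\in H^*$ by
$$(F^{-1})_{\la,\omega_i}(x_i\otimes c_i)=c_i\otimes f_i,\qquad F_{\omega_i,\la}(c_i\otimes f)=g_i(f)\,x_i\otimes c_i\quad(f\in H).$$
By (S2) and (S1), we have $f_i\in\Lambda$ and $g_i(M)\subseteq R$.

The generators for the second specialization are multiples of $c_i$ and $x_i$ by powers of $t$, say $t^{b_i}x_i$ for the latter. The scaling of $c_i$ cancels in both definitions. So the same argument gives
\begin{equation}\label{rescale}
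t^{b_i}f_i\in\Lambda',\qquad t^{-b_i}g_i(M')\subseteq R.
\end{equation}
This rescaling conjugates the matrix $G_{ij}=g_j(f_i)$ by a diagonal matrix. In particular, it does not change the principal minors of $G$.

\smallskip\noindent\emph{A principal minor of $G$ of size $m-1$ is a unit.}
We check this in the category of tilting modules at $t=0$, keeping the same letters for reductions. Let $c_i^\vee$ and $x_i^\vee$ be the sections of $c_i$ and $x_i$. Then
$$f_i=c_i\circ(1\otimes x_i)\circ(c_i^\vee\otimes1),\qquad g_j(f)=f\circ g_j^\vee,\qquad g_j^\vee=(c_j\otimes1)\circ(1\otimes x_j^\vee)\circ c_j^\vee.$$

We first show that the $f_i$ are linearly independent. Write $u_\xi$ for a highest weight vector of $T_\xi$, and $F_j$ for the lowering generators of the quantum group. Define a functional $\phi_i$ on the zero weight space $T_\gamma[0]$ by $x_i(u_{\omega_i}\otimes y)=\phi_i(y)u_{\omega_i}$. Then $f_i(u_\la\otimes y)=\phi_i(y)u_\la$.

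The coefficient of $u_{\omega_i}$ in $x_i$ is a nonzero functional on $T_{\omega_i}\otimes T_\gamma$ which vanishes on the images of all divided powers of the $F_j$. These images and $u_{\omega_i}\otimes T_\gamma$ span the tensor product, so $\phi_i\neq0$. For $j\neq i$ we have $F_ju_{\omega_i}=0$, and hence $\phi_i$ vanishes on $F_jT_\gamma[\alpha_j]$. Finally, $T_\gamma[0]$ is spanned by the spaces $F_jT_\gamma[\alpha_j]$ with $\alpha_j$ short, and its dimension is the number of short simple roots. So these spaces are independent lines, and the $\phi_i$ are nonzero multiples of distinct vectors in the dual basis. By (Q3), the $f_i$ are therefore a basis of $\Hom(T_\la\otimes T_\gamma,T_\la)$.

Each $T_\xi$ with $\xi\in\cA$ has a nondegenerate symmetric contravariant form, and tensor products of these forms are contravariant \cite[Chapter 19]{Lu}. Write $\dagger$ for the adjoint. By multiplicity one, $c_j^\dagger$ and $x_j^\dagger$ are nonzero multiples of $c_j^\vee$ and $x_j^\vee$. So $g_j^\vee$ is a nonzero multiple of $f_j^\dagger$.

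Up to rescaling its columns, the reduction of $G$ is thus the symmetric matrix $(f_i\circ f_j^\dagger)$. This is the matrix of the composition pairing, whose rank is $\dim N=m-1$. A symmetric matrix of rank $m-1$ has a nonzero principal minor of size $m-1$, as required.

\smallskip\noindent\emph{The projection.}
Choose $J\subset I_\la$ of size $m-1$ such that the principal submatrix $G_J$ is invertible over $R$, and set
$$\pi(f)=\sum_{i,j\in J}g_j(f)\,(G_J^{-1})_{ji}\,f_i.$$
This is an idempotent of rank $m-1$ with $\pi(M)\subseteq\Lambda$. Its reduction is an idempotent of rank $m-1$ with image in $N$, so the image equals $N$. The map $\pi$ is unchanged by the rescaling \eqref{rescale}, and so is $\det G_J$. Hence the same statements hold for the second specialization.
\end{proof}

Define the \emph{connection} of $\cC$ to be the collection of spaces $N(\la,a;\mu)$ for $a\in S$, together with the recouplings
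$$B:\bigoplus_{\mu\in\cA}N(\la,a;\mu)\otimes N(\mu,b;\nu)\to\bigoplus_{\mu\in\cA}N(\la,b;\mu)\otimes N(\mu,a;\nu),\qquad a,b\in S.$$
The connection of $\cC'$ is defined in the same way.

Set $E(\la,a;\mu)=\pi H(\la,a;\mu)$. Restrict the generic recoupling $B$ to the spaces $E\otimes E$ in the channels from $\cA$, discard the output channels outside $\cA$, and apply $\pi\otimes\pi$. This gives $K$-linear maps
$$\mathbf B:\bigoplus_{\mu\in\cA}E(\la,a;\mu)\otimes E(\mu,b;\nu)\to\bigoplus_{\mu\in\cA}E(\la,b;\mu)\otimes E(\mu,a;\nu).$$
Lemma \ref{split} and (S2) give the following.

\begin{corollary}\label{twolattices}
The maps $\mathbf B$ preserve the lattices $\pi(M)\subset E$, and their reduction is the connection of $\cC$. They also preserve the lattices $\pi(M')\subset E$, and their reduction is the connection of $\cC'$.
\end{corollary}

\subsection{Step 3: deformation}
We first recall how the connection determines the category. For a sequence $w=(a_1,\dots,a_n)$ in $S$, the space $\Hom(a_1\otimes\cdots\otimes a_n,\mu)$ is the \emph{path space}
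$$P_w^\mu=\bigoplus N(0,a_1;\mu_1)\otimes N(\mu_1,a_2;\mu_2)\otimes\cdots\otimes N(\mu_{n-1},a_n;\mu).$$
The full subcategory of $\cC$ on these tensor products can be described as follows.
\begin{enumerate}
\item A morphism $f:w\to w'$ is a family of linear maps $P_{w'}^\mu\to P_w^\mu$, for $\mu\in\cA$.
\item The morphism $f\otimes1_u$ acts by $f$ on the initial segment of a path.
\item The braiding of two sequences is a product of maps $B$ acting on consecutive steps of a path.
\item The morphism $1_u\otimes f$ is obtained by conjugating $f\otimes1_u$ with the braiding.
\end{enumerate}
By Lemma \ref{connected} and (S0), every simple object occurs in one of these tensor products. So $\cC$ is the additive and idempotent completion of this subcategory. The same holds for $\cC'$.

Rules (1)--(4) make sense for any collection of invertible maps $B$. The statement that they define a strict braided monoidal category is a system of polynomial identities in the entries of $B$ and $B^{-1}$. Changing bases in the spaces $N(\la,a;\mu)$ gives an isomorphic category.

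\begin{proof}[Proof of Theorem \ref{main}]
By the elementary divisor theorem, each space $E$ has a basis $\{e\}$ of $\pi(M)$ such that $\{t^{d(e)}e\}$ is a basis of $\pi(M')$, for some integers $d(e)$. Give the matrix entry of $\mathbf B$ from $e_1\otimes e_2$ to $e_3\otimes e_4$ the degree
$$\delta=d(e_1)+d(e_2)-d(e_3)-d(e_4).$$
If this entry is $b$ in the first basis, it is $t^\delta b$ in the second. By Corollary \ref{twolattices}, both lie in $R$. Let $B$ and $B'$ be the reductions in the two bases. It follows that:
\begin{enumerate}
\item $B$ has nonzero entries only in degrees $\delta\geq0$;
\item $B'$ has nonzero entries only in degrees $\delta\leq0$;
\item $B$ and $B'$ have the same part $B_0$ of degree zero.
\end{enumerate}
Since $B$ and $B'$ are invertible, $\mathbf B^{-1}$ also preserves both families of lattices. So the same statements hold for the inverses.

Let $B_s$ be obtained from $B$ by multiplying each entry of degree $\delta$ by $s^\delta$. Then $B_s$ and $B_s^{-1}$ are polynomial in $s$, and the value of $B_s$ at $s=0$ is $B_0$. For $s\neq0$, $B_s$ differs from $B$ by the change of basis $e\mapsto s^{d(e)}e$. Thus $B_s$ satisfies the polynomial identities above for all $s\neq0$, and hence also for $s=0$.

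We obtain a family $\cC_s$ of semisimple braided monoidal categories with simple objects labelled by $\cA$, and $\cC_s\simeq\cC$ for $s\neq0$. The fusion multiplicities are ranks of idempotents that depend polynomially on $s$, so they are constant. By the theorem of Etingof and Penneys, $\cC_0$ is rigid, and hence is a braided fusion category.

By Ocneanu rigidity, the family $\cC_s$ is trivial over $\C[[s]]$. Therefore $\cC$ and $\cC_0$ are equivalent over $\C((s))$, by an equivalence that preserves labels. Such an equivalence is a solution of finitely many polynomial equations with complex coefficients. So one exists over $\C$.

The same argument applies to $B'$, with $s^{-\delta}$ in place of $s^\delta$, and it yields the same category $\cC_0$. Hence $\cC\simeq\cC_0\simeq\cC'$ as braided tensor categories, with labels preserved. The twist of the object $\la$ is $e^{2\pi ih_\la}$ on both sides, so the equivalence is ribbon.
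\end{proof}

\section{Applications}\label{sec:app}

\subsection{Galois conjugation}
Let $D$ be a positive multiple of $r$ such that $D(\la,\mu)\in\mathbb Z$ for all weights $\la,\mu$. The ribbon category $\cC(\g,\kappa)$ is obtained from Lusztig's integral form by specializing one parameter to $e^{\pi i/D\kappa}$. If $q$ is coprime to $2Dp$, there is an automorphism $\sigma$ of $\C$ with $\sigma(e^{\pi i/Dp})=e^{\pi iq/Dp}$. Conjugation by $\sigma$ takes $\cC(\g,p)$ to $\cC(\g,p/q)$. Theorem \ref{main} therefore gives the following.

\begin{corollary}\label{galois}
Let $k=p/q-h^\vee$ be admissible.
\begin{enumerate}
\item The fusion rules of $\KL_k(\g)$ are given by the formula in {\rm(Q2)}.
\item If $q$ is coprime to $2Dp$, then $\KL_k(\g)$ is the Galois conjugate by $\sigma$ of the category of integrable modules at level $p-h^\vee$, with highest weights preserved. In particular, it is modular.
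\end{enumerate}
\end{corollary}

\subsection{Gluing of building blocks}
We can now identify the categories along which rational cosets are glued to affine vertex algebras.

\begin{corollary}\label{mirror}
Let $k$ be admissible, and let $C$ be a strongly rational vertex operator algebra. Let $A$ be a simple conformal extension of $L_k(\g)\otimes C$ in which the two factors are mutual commutants. Write $A=\bigoplus_{\la\in I}L(\la)\otimes C_\la$ with all $C_\la\neq0$. Then the $C_\la$ are the simple objects of a fusion category of $C$-modules. This category is braid-reversed equivalent to the full subcategory of $\cC(\g,\kappa)$ with simple objects $T_\la$, $\la\in I$.
\end{corollary}

\begin{proof}
By \cite{CKM}, this holds with $\KL_k(\g)$ in place of $\cC(\g,\kappa)$. Now apply Theorem \ref{main}.
\end{proof}

\subsection{New level-rank dualities}

\begin{proof}[Proof of Theorem \ref{levelrank}]
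For $q=1$ the statement is the classical level-rank duality; see \cite{ORS}. The vertex superalgebra of $4nm$ free fermions decomposes as
$$\bigoplus_\la L_m(\la)\otimes L_n(\la^t)$$
under $L_m(\fsp_{2n})\otimes L_n(\fsp_{2m})$. The summand labelled by $\la$ has parity $|\la|$ and lowest weight $|\la|/2$.

Extensions by vertex operator superalgebras correspond to commutative superalgebra objects whose twist squares to the identity, and this correspondence preserves simplicity \cite{HKL,CKaL}. The relevant tensor category for a tensor product of vertex algebras is the Deligne product \cite{CKM}. So the free fermions give such a superalgebra in $\KL_m(\fsp_{2n})\boxtimes\KL_n(\fsp_{2m})$, and it is simple.

For both Lie algebras we may take $D=2$, and both shifted levels equal $p$. Since $q$ is coprime to $4p$, Corollary \ref{galois}(2) applies to the two factors with the same automorphism $\sigma$. Conjugating by $\sigma$ gives a simple commutative superalgebra in $\KL_k(\fsp_{2n})\boxtimes\KL_{k'}(\fsp_{2m})$ with underlying object $A_q(n,m)$. It is therefore a simple vertex operator superalgebra.

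Passing from shifted level $p$ to $p/q$ multiplies all the numbers $h_\la$ by $q$. This gives the lowest weights $q|\la|/2$. Finally, the vacuum module of either factor occurs only in the summand $\la=\emptyset$, so the two factors are mutual commutants.
\end{proof}

\begin{remark}
The bifundamental fields of $A_q(n,m)$ have weight $q/2$. Under Drinfeld-Sokolov reduction, each Jordan block of size $q$ contributes fields of weight $1/2$, which should be free fermions. We expect this to exhibit exceptional $\cW$-algebras of type $C$ as extensions of tensor products of the rational cosets $\cC_\ell(m)$, as predicted in \cite{CKL}. We do not prove this here.
\end{remark}

\end{document}
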